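\documentclass{amsart}
\usepackage{amssymb}

\def\EE{{\mathcal E}}
\def\X{{\mathcal X}}
\def\E{{\mathbb E}}
\def\Prob{{\mathbb P}}
\def\var{{\rm Var}}
\def\ent{{\rm Ent}}
\def\osc{{\rm osc}}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{theorem}{Theorem}[section]

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\numberwithin{equation}{section}

\begin{document}

\title{Sharp Mixing Time Bounds via the Pseudospectral Profile}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The spectral profile bounds the $L^\infty$ mixing time of a finite Markov chain from above, but the bound can have the wrong order. We replace the Dirichlet eigenvalue of a set by a Rayleigh quotient in two functions. The resulting profile, computed for the chain run alongside its time reversal, determines the $L^\infty$ mixing time up to universal constants, with no assumption of reversibility, laziness or regularity. For reversible chains we also identify the best upper bound that is monotone in the jump rates. As applications, we derive a uniform mixing bound from the modified log-Sobolev inequality, and show that the bases-exchange walk on a matroid of rank $r$ with $n$ elements mixes uniformly in time $O(r\log n)$.
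\end{abstract}

\maketitle

\section{Introduction} \label{sec:intro}

Many bounds on mixing time express the principle that a chain mixes quickly if no small set can hold it for long. Lov\'asz and Kannan \cite{LK} and Morris and Peres \cite{MP} measured this by the conductance of sets of each size. Goel, Montenegro and Tetali \cite{GMT} used Dirichlet eigenvalues instead. Their spectral profile bound recovers the estimates given by conductance, log-Sobolev and Nash inequalities, and it has remained the sharpest general geometric bound on the $L^\infty$ mixing time (see \cite{HK}).

That bound does not always have the right order. Kozma \cite{Kozma} showed that for reversible chains it can be too large by a factor of order $\log\log(1/\pi_*)$, and by no more, where $\pi_*$ is the least stationary probability. Hermon \cite{Hermon} showed that no quantity which is stable under bounded changes of the edge weights can determine the mixing time. On the positive side, Hermon and Peres \cite{HP} characterized the $L^\infty$ mixing time of a \emph{reversible} chain through the tails of exit times from small sets. Their characterization fails without reversibility, already on the directed cycle. The hitting time characterizations known to us in that setting concern time-averaged chains \cite{PS,Hermon2}, or total variation distance and moving targets \cite{SW}.

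We introduce a ``pseudospectral profile'' and prove that it determines the $L^\infty$ mixing time of \emph{every} finite chain up to universal constants. There are two changes to the method of \cite{GMT}. The Rayleigh quotient acquires a second function and one extra term in its denominator, which makes it encode exponential moments of exit times. It is then evaluated on the pair formed by the chain and an independent copy of its time reversal. The second step is modelled on the fact in ergodic theory that a system is weakly mixing exactly when its square is ergodic. It takes the place of the maximal inequality used in \cite{HP}, and extends the exit time characterization of that paper to all chains.

By Hermon's result, a sharp formula cannot be stable under comparison of chains. For reversible chains, however, a simple restriction on the test functions gives a bound that is stable, and we show that this is the best bound that is monotone in the jump rates. On Hamming graphs it beats the spectral profile by a factor of order $\log\log(1/\pi_*)$. This example also answers Kozma's question of whether such a loss can occur on transitive graphs. As a further application, we obtain $L^\infty$ bounds from the modified log-Sobolev inequality.

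The rest of Section~\ref{sec:intro} fixes notation and states the results. Section~\ref{sec:upper} proves the upper bounds, in continuous and in discrete time. Section~\ref{sec:lower} proves the matching lower bounds and the optimality of the monotone bound. Examples and applications are in Section~\ref{sec:apps}.

\subsection{Preliminaries}
Let $\X$ be a finite set with at least two points. A chain on $\X$ is given by an irreducible matrix of jump rates $K(x,y)\geq0$. Its Laplacian and semigroup are
$$\Delta f(x)=\sum_y K(x,y)\,[f(x)-f(y)],\qquad H_t=e^{-t\Delta}.$$
When $K$ is stochastic, $\Delta=I-K$. We write $\pi$ for the stationary distribution, $\pi_*=\min_x\pi(x)$, and $\pi(f)$ for the mean of $f$. Norms and inner products are taken with respect to $\pi$. The time reversal has rates $K^*(x,y)=\pi(y)K(y,x)/\pi(x)$ and semigroup $H_t^*$, and the chain is reversible if $K=K^*$. The notation $a\asymp b$ means that $a/b$ lies between two positive universal constants.

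\begin{definition}
With $h_t(x,y)=H_t(x,y)/\pi(y)$, the $L^\infty$ mixing time is
$$\tau_\infty(\epsilon)=\min\Big\{t\geq0:\ \max_{x,y}|h_t(x,y)-1|\leq\epsilon\Big\}.$$
\end{definition}

The Dirichlet form is $\EE(g,f)=\langle\Delta g,f\rangle$, and the spectral gap is $\lambda_1=\inf_f\EE(f,f)/\var(f)$. For reversible chains,
\begin{equation}\label{eq:dirichlet}
\EE(g,f)=\frac12\sum_{x,y}\pi(x)K(x,y)\,[g(x)-g(y)]\,[f(x)-f(y)].
\end{equation}

We use the following standard facts. For $q\geq1$, the norms $\|h_t(x,\cdot)\|_q$ and $\|h_t(\cdot,y)\|_q$ are non-increasing in $t$. Let $\|\cdot\|_0$ denote the operator norm on the mean-zero subspace of $L^2(\pi)$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:CS}
|h_{2t+s}(x,y)-1|\leq\|H_s\|_0\,\|h_t(x,\cdot)-1\|_2\,\|h_t(\cdot,y)-1\|_2 .
\end{equation}
For reversible chains, $h_{2t}(x,x)=\|h_t(x,\cdot)\|_2^2$ is non-increasing, and $\max_{x,y}|h_t(x,y)-1|=\max_xh_t(x,x)-1$.

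Let $c_0^+(S)$ be the set of non-negative functions that vanish off $S$ and are not identically zero. The spectral profile $\Lambda(r)$ is the infimum of $\EE(f,f)/\var(f)$ over non-constant $f\in c_0^+(S)$ and sets with $\pi(S)\leq r$. Theorem 1.1 of \cite{GMT} states that
\begin{equation}\label{eq:GMT}
\tau_\infty(\epsilon)\leq\int_{4\pi_*}^{4/\epsilon}\frac{2\,dv}{v\Lambda(v)}.
\end{equation}

\subsection{Statement of the Main Results}

\begin{definition}\label{def:lambda}
For a non-empty proper subset $S\subset\X$ and $\eta>0$, let
$$\lambda(S,\eta)=\inf_{f\in c_0^+(S)}\ \sup_{g\in c_0^+(S)}\
\frac{\EE(g,f)}{\langle g,f\rangle+\eta\,\|g\|_\infty\|f\|_1}.$$
The \emph{pseudospectral profile} is $\Psi(r,\eta)=\min_{0<\pi(S)\leq r}\lambda(S,\eta)$, with $\Psi(r,\eta)=\infty$ for $r<\pi_*$. For $0<v\leq1$, set
$$\Theta_K(v)=\sup_{0<\eta\leq1/2}\frac{\log(1/\eta)}{\Psi(\eta v,\eta)},
\qquad \Theta_K=\Theta_K(1).$$
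\end{definition}

At $\eta=0$ this is the classical minimax formula for the lowest Dirichlet eigenvalue of $S$ (see \cite{BV}). For $\eta>0$ it gives the lowest approximate eigenvalue with relative error $\eta$, in a sense made precise after Lemma~\ref{lem:exit}. The role of the spectral gap is played by the analogous quantity
$$\gamma(\epsilon)=\inf\big\{{\rm Re}\,z>0:\ \|\Delta f-zf\|_2\leq\epsilon\,({\rm Re}\,z)\|f\|_2
\text{ for some }f\neq0,\ \pi(f)=0\big\},$$
where $z$ and $f$ are complex. Pairing $\Delta f-zf$ with $f$ shows that $\gamma(\epsilon)\geq\lambda_1/(1+\epsilon)$. For reversible chains an eigenfunction gives equality.

\begin{definition}
The \emph{pair chain} $\hat K$ on $\X\times\X$ consists of a copy of $K$ and an independent copy of $K^*$. Its semigroup is $H_t\otimes H_t^*$, and its stationary distribution is $\pi\otimes\pi$.
\end{definition}

Our main result is the following two-sided replacement for \eqref{eq:GMT}.

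\begin{theorem}\label{thm:main}
Every irreducible finite chain satisfies
$$\tfrac1{12}\,\Theta_{\hat K}\leq\tau_\infty(1/4)\leq960\,\Theta_{\hat K},$$
and for all $0<\epsilon\leq1/4$,
$$\tau_\infty(\epsilon)\asymp\Theta_{\hat K}+\frac{\log(1/\epsilon)}{\gamma(\epsilon)}.$$
If the chain is reversible, both statements also hold with $\Theta_K$ in place of $\Theta_{\hat K}$.
\end{theorem}

Being two-sided, this estimate is never worse than \eqref{eq:GMT} by more than a universal factor. Theorem~\ref{thm:discrete} gives a discrete-time version that needs no holding probability. The reversible case could also be deduced, with other constants, from \cite{HP} and Lemma~\ref{lem:rho} below. Our proof does not use \cite{HP}.

An extremal description of the mixing time in terms of the Dirichlet form was asked for in \cite[p.~720]{DS} and \cite[Open Problem 8.23]{AF}; see the discussion in \cite{Hermon}. Theorem~\ref{thm:main} gives one. It is consistent with \cite{Hermon} because the terms of \eqref{eq:dirichlet} can have either sign.

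Values $\epsilon>1$ describe the early decay of the heat kernel, and these are governed by $\Theta(v)$ for $v<1$. Let $\hat K_k$ consist of $k$ independent copies of $\hat K$. In contrast with the lower bound in \cite[Theorem 3.1]{GMT}, the next result assumes no regularity of the profile.

\begin{theorem}\label{thm:range}
For a reversible chain and $\epsilon\geq35$,
$$\frac14\,\Theta_K\Big(\frac1{1+\epsilon}\Big)\leq\tau_\infty(\epsilon)\leq36\,\Theta_K\Big(\frac{36}{1+\epsilon}\Big).$$
For any chain, any $\epsilon>0$, and any $k\geq1$ such that $v_k=36(1+\epsilon)^{1-2k}\leq1$,
$$\tfrac14\,\Theta_{\hat K_k}\big((1+\epsilon)^{-2k}\big)\leq\tau_\infty(\epsilon)\leq72\,\Theta_{\hat K_k}(v_k).$$
Moreover, $\limsup_{k\to\infty}\Theta_{\hat K_k}(v_k)\leq4\,\tau_\infty(\epsilon)$.
\end{theorem}

A useful feature of \eqref{eq:GMT} is that its right side can only decrease when jump rates are raised. The mixing time itself has no such monotonicity. For reversible $K$, write $K'\geq K$ if $K'$ is reversible with respect to the same $\pi$ and $K'(x,y)\geq K(x,y)$ for all $x\neq y$.

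\begin{definition}
Functions $f$ and $g$ are \emph{similarly ordered} if $[f(x)-f(y)][g(x)-g(y)]\geq0$ for all $x,y$. Define $\lambda^+(S,\eta)$ and $\Theta_K^+$ as in Definition~\ref{def:lambda}, with the supremum over $g$ restricted to functions similarly ordered with $f$.
\end{definition}

\begin{theorem}\label{thm:monotone}
Every reversible chain satisfies
$$\tfrac1{12}\,\Theta_K^+\leq\sup_{K'\geq K}\tau_\infty^{K'}(1/4)\leq960\,\Theta_K^+.$$
\end{theorem}

Consequently, let $B(K)$ be any upper bound on $\tau_\infty(1/4)$ that is valid for all reversible chains and does not increase when rates are raised, such as \eqref{eq:GMT}. Then $\Theta_K^+\leq12\,B(K)$ for every reversible $K$. We do not know the analogue of Theorem~\ref{thm:monotone} for non-reversible chains, and we have not tried to optimize any of the numerical constants.

\section{Upper Bounds on Mixing Time}\label{sec:upper}

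\subsection{Exit Times}
We begin with the probabilistic meaning of $\lambda(S,\eta)$. Let $(X_t)$ be the chain, and let $T_S=\inf\{t\geq0:X_t\notin S\}$.

\begin{lemma}\label{lem:exit}
The number $\lambda(S,\eta)$ is the unique $\theta>0$ such that
$$\max_x\E_xe^{\theta T_S}=1+1/\eta.$$
\end{lemma}

\begin{proof}
Let $\Delta_S$ be the submatrix of $\Delta$ indexed by $S$, so that $e^{-t\Delta_S}(x,y)=\Prob_x(X_t=y,\,T_S>t)$. By the Perron--Frobenius theorem, the least real part $\theta_0$ of an eigenvalue of $\Delta_S$ is itself an eigenvalue, and it has a probability vector as a left eigenvector. Started from that vector, $T_S$ is exponential with rate $\theta_0$, and $\theta_0>0$ by irreducibility. For $0\leq\theta<\theta_0$, the matrix
$$G=(\Delta_S-\theta)^{-1}=\int_0^\infty e^{\theta t}e^{-t\Delta_S}\,dt$$
is non-negative, and $\E_xe^{\theta T_S}=1+\theta\,G1(x)$ for $x\in S$. Thus $\max_x\E_xe^{\theta T_S}$ increases continuously and strictly from $1$ to $\infty$ on $[0,\theta_0)$, and the equation has a unique solution $\theta$. We exhibit a saddle point with value $\theta$. Functions on $S$ are extended by zero.

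Let $g_0=\theta\,G1$. Then $\|g_0\|_\infty=1/\eta$ and $\Delta g_0=\theta g_0+\theta$ on $S$. For every $f\in c_0^+(S)$,
$$\EE(g_0,f)=\theta\big(\langle g_0,f\rangle+\eta\|g_0\|_\infty\|f\|_1\big),$$
and so $\lambda(S,\eta)\geq\theta$.

Next let $x_0$ maximize $g_0$, and put $f_0(y)=G(x_0,y)/\pi(y)$. Then $\langle\phi,f_0\rangle=G\phi(x_0)$ for every function $\phi$ on $S$. In particular $\|f_0\|_1=1/(\eta\theta)$. For every $g\in c_0^+(S)$,
$$\EE(g,f_0)=\theta\langle g,f_0\rangle+g(x_0)\leq\theta\big(\langle g,f_0\rangle+\eta\|g\|_\infty\|f_0\|_1\big),$$
and so $\lambda(S,\eta)\leq\theta$.
\end{proof}

The proof shows that $\lambda(S,\eta)$ is the least $\theta>0$ with $\|(\Delta_S-\theta)^{-1}\|_{\infty\to\infty}\geq1/(\eta\theta)$, which explains the word ``pseudospectral''. To pass from moments to tails, define
$$\rho_K(v)=\min\Big\{t\geq0:\ \Prob_x(T_S>t)\leq\frac{\pi(S)}v\text{ for all $x$ and all $S$ with }\pi(S)\leq\frac v2\Big\}.$$
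Up to constants, $\rho_K=\rho_K(1)$ is the parameter introduced by Hermon and Peres \cite{HP}. By the Markov property, for $\pi(S)\leq v/2$ and integers $j\geq0$,
\begin{equation}\label{eq:submult}
\Prob_x\big(T_S>j\rho_K(v)\big)\leq(\pi(S)/v)^j .
\end{equation}

\begin{lemma}\label{lem:rho}
For every chain and $0<v\leq1$, we have $\frac13\rho_K(v)\leq\Theta_K(v)\leq4\rho_K(v)$.
\end{lemma}

\begin{proof}
Both quantities vanish if $v<2\pi_*$, and otherwise both are positive. Abbreviate them to $\rho$ and $\Theta$.

Let $\eta\leq1/2$ and $0<\pi(S)\leq\eta v$, and put $\theta=\log(1/\eta)/(4\rho)$. Split time into intervals of length $2\rho$. By \eqref{eq:submult},
$$\E_xe^{\theta T_S}\leq\sum_{j\geq0}\eta^{-(j+1)/2}\,\eta^{2j}\leq2\eta^{-1/2}\leq1+1/\eta .$$
Lemma~\ref{lem:exit} gives $\lambda(S,\eta)\geq\theta$, and hence $\Theta\leq4\rho$.

Conversely, let $S$ be non-empty with $\eta=\pi(S)/v\leq1/2$. Then $\lambda(S,\eta)\,\Theta\geq\log(1/\eta)$. By Lemma~\ref{lem:exit} and Markov's inequality, $\Prob_x(T_S>3\Theta)\leq(1+1/\eta)\eta^3\leq\eta$. Hence $\rho\leq3\Theta$.
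\end{proof}

\subsection{Pseudospectral Profile Bounds}
For a general chain, exit times control only time averages of the heat kernel. Given $t>0$, let
$$A=\frac1t\int_t^{2t}H_s\,ds,\qquad a_n(x,y)=\frac{A^n(x,y)}{\pi(y)}.$$
Note that $A^n=\int H_s\,\nu_n(ds)$ for a probability measure $\nu_n$ on $[nt,2nt]$. We first bound $A$, and then use the pair chain to remove the averaging. As in \cite{HP}, the first step stops the chain when it leaves a suitable level set.

\begin{lemma}\label{lem:L2}
If $t\geq3\rho_K(v)$, then $\|a_1(x,\cdot)\|_2^2\leq36/v$ for every $x$.
\end{lemma}

\begin{proof}
Let $B$ be a non-empty set with $b=2\pi(B)/v\leq1/16$. Put
$$g=\frac1t\int_0^{2t}H_s1_B\,ds,\qquad S=\{g>b^{3/4}\}.$$
Since $\pi(g)=bv$, we have $\pi(S)\leq b^{1/4}v\leq v/2$. So $\Prob_x(T_S>t)\leq b^{3/4}$ by \eqref{eq:submult}. On the event $\{T_S\leq t\}$,
$$\frac1t\int_t^{2t}1_B(X_s)\,ds\leq\frac1t\int_{T_S}^{T_S+2t}1_B(X_s)\,ds .$$
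Given the path up to time $T_S$, the right side has expectation $g(X_{T_S})\leq b^{3/4}$. The left side is always at most $1$. Therefore
\begin{equation}\label{eq:smallset}
A(x,B)\leq2\big(2\pi(B)/v\big)^{3/4}\qquad\text{whenever }\pi(B)\leq v/32 .
\end{equation}

Now let $B_u=\{y:a_1(x,y)>u\}$ and $m(u)=A(x,B_u)\leq1$, so that $\pi(B_u)\leq m(u)/u$. For $u\geq32/v$, \eqref{eq:smallset} gives $m(u)\leq2\big(2m(u)/(uv)\big)^{3/4}$, that is, $m(u)\leq128(uv)^{-3}$. Thus
\[
\|a_1(x,\cdot)\|_2^2=\int_0^\infty m(u)\,du\leq\frac{32}v+\frac1{16v}\leq\frac{36}v. \qedhere
\]
\end{proof}

Write $\osc(f)=\max f-\min f$.

\begin{lemma}\label{lem:osc}
If $t\geq8\rho_K$, then $\osc(Af)\leq\frac12\osc(f)$ for every real function $f$.
\end{lemma}

\begin{proof}
Let $F=Af$. Then $\Delta F=(H_tf-H_{2t}f)/t$, so $\|\Delta F\|_\infty\leq\osc(f)/t$. Let $m$ be a median of $F$ and let $S=\{F>m\}$. Since $\pi(S)\leq1/2$, \eqref{eq:submult} gives $\E_xT_S\leq2\rho_K\leq t/4$. By Dynkin's formula,
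$$F(x)=\E_xF(X_{T_S})+\E_x\int_0^{T_S}\Delta F(X_s)\,ds\leq m+\tfrac14\osc(f).$$
The same argument applied to $-F$ gives $F\geq m-\frac14\osc(f)$.
\end{proof}

The next lemma is the reason for introducing the pair chain. Certain entries of its heat kernel are even powers of $h_s(x,y)$, and summing these over $y$ produces a quantity that is monotone in time.

\begin{lemma}\label{lem:pair}
Let $a_n$ be the averaged densities of the chain $\hat K_k$, and let $h$ be the heat kernel of $K$. Then
\begin{equation}\label{eq:pair1}
\max a_2\leq\max_z\|a_1(z,\cdot)\|_2^2,
\end{equation}
and for all $n\geq1$ and $x,y\in\X$,
\begin{equation}\label{eq:pair2}
\|h_{2nt}(x,\cdot)\|_{2k}^{2k}\leq\max a_n,\qquad\|h_{2nt}(\cdot,y)\|_{2k}^{2k}\leq\max a_n .
\end{equation}
\end{lemma}

\begin{proof}
For states $z=(x_i,y_i)_{i\leq k}$ and $w=(x_i',y_i')_{i\leq k}$, the heat kernel of $\hat K_k$ is
$$\hat h_s(z,w)=\prod_{i=1}^kh_s(x_i,x_i')\,h_s(y_i',y_i).$$
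Let $\sigma$ exchange the two members of every pair. It preserves the stationary distribution $\hat\pi$, and the formula shows that $\hat h_s(w,\sigma z)=\hat h_s(z,\sigma w)$. Hence
$$a_2(z,\sigma z')=\sum_w\hat\pi(w)\,a_1(z,w)\,a_1(z',\sigma w),$$
and \eqref{eq:pair1} follows from the Cauchy--Schwarz inequality.

Now take $z=((x,y),\dots,(x,y))$. Then $\hat h_s(z,\sigma z)=h_s(x,y)^{2k}$, so
$$\int h_s(x,y)^{2k}\,\nu_n(ds)=a_n(z,\sigma z)\leq\max a_n .$$
Average this over $y$, or over $x$, with respect to $\pi$. The resulting $L^{2k}$ norms are non-increasing in $s$, and $\nu_n$ is supported in $[0,2nt]$. This gives \eqref{eq:pair2}.
\end{proof}

For a reversible chain no second copy is needed. Its own averaged densities satisfy \eqref{eq:pair1} because $a_1$ is symmetric, and the monotonicity of $h_s(x,x)$ gives
\begin{equation}\label{eq:rev}
h_{2nt}(x,x)\leq a_n(x,x).
\end{equation}

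The last ingredient handles small $\epsilon$. It is a quantitative form of the Gearhart--Pr\"uss theorem, and we include the standard proof (compare \cite{HS}).

\begin{lemma}\label{lem:GP}
For $0<\epsilon\leq1/4$ and $s=5\log(1/\epsilon)/\gamma(\epsilon)$, we have $\|H_s\|_0\leq\epsilon$.
\end{lemma}

\begin{proof}
We work on mean-zero functions, with $R(z)=(\Delta-z)^{-1}$. Fix $0<\theta<\gamma(\epsilon)$. By the definition of $\gamma(\epsilon)$, all eigenvalues have real part greater than $\theta$, and $\|R(\theta+i\omega)\|_0\leq1/(\epsilon\theta)$ for real $\omega$. The identity
$$R(\theta+i\omega)=\big(I+2\theta R(\theta+i\omega)\big)R(-\theta+i\omega)$$
and the bound $1+2/\epsilon\leq\epsilon^{-2}$ give $\|R(\theta+i\omega)f\|_2\leq\epsilon^{-2}\|R(-\theta+i\omega)f\|_2$. By Plancherel's theorem, for $\|f\|_2=1$,
$$\int_0^\infty e^{2\theta u}\|H_uf\|_2^2\,du\leq\epsilon^{-4}\int_0^\infty e^{-2\theta u}\|H_uf\|_2^2\,du\leq\frac{\epsilon^{-4}}{2\theta}.$$
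The same estimate holds for $H^*$. For unit vectors $f$ and $g$, it follows that
$$s\,e^{\theta s}|\langle H_sf,g\rangle|
=\Big|\int_0^s\big\langle e^{\theta u}H_uf,\ e^{\theta(s-u)}H_{s-u}^*g\big\rangle\,du\Big|\leq\frac{\epsilon^{-4}}{2\theta}.$$
Letting $\theta\to\gamma(\epsilon)$ gives $\|H_s\|_0\leq\epsilon/(10\log(1/\epsilon))\leq\epsilon$.
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorem~\ref{thm:main}]
Let $\rho=\rho_{\hat K}$ and $t=8\rho$, and form $A$ and $a_n$ for the pair chain. Lemma~\ref{lem:L2} and \eqref{eq:pair1} give $0\leq a_2\leq36$. The function $a_{10}(\cdot,w)=A^8a_2(\cdot,w)$ has mean $1$, and by Lemma~\ref{lem:osc} its oscillation is at most $36/2^8<1/4$. So $a_{10}\leq5/4$, and \eqref{eq:pair2} with $k=1$ gives
\begin{equation}\label{eq:L2mix}
\|h_{160\rho}(x,\cdot)-1\|_2^2\leq\tfrac14,\qquad\|h_{160\rho}(\cdot,y)-1\|_2^2\leq\tfrac14 .
\end{equation}
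By \eqref{eq:CS} and Lemma~\ref{lem:rho},
\begin{equation}\label{eq:upper}
\tau_\infty(1/4)\leq320\,\rho_{\hat K}\leq960\,\Theta_{\hat K}.
\end{equation}
Using Lemma~\ref{lem:GP} in \eqref{eq:CS} gives $\tau_\infty(\epsilon)\leq960\,\Theta_{\hat K}+5\log(1/\epsilon)/\gamma(\epsilon)$.

If $K$ is reversible, run the same argument for $K$ itself, with $\rho=\rho_K$. Then \eqref{eq:rev} gives $h_{320\rho}(x,x)\leq h_{160\rho}(x,x)\leq5/4$, which is again \eqref{eq:L2mix}.
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorem~\ref{thm:range}]
In the reversible case, let $v=36/(1+\epsilon)$ and $t>9\,\Theta_K(v)$, so that $t>3\rho_K(v)$. By \eqref{eq:rev} and Lemma~\ref{lem:L2}, $h_{4t}(x,x)\leq1+\epsilon$. Thus $\tau_\infty(\epsilon)\leq4t$.

In general, let $t>9\,\Theta_{\hat K_k}(v_k)$. Lemmas~\ref{lem:L2} and~\ref{lem:pair} give
$$\|h_{4t}(x,\cdot)\|_{2k}^{2k}\leq36/v_k=(1+\epsilon)^{2k-1}.$$
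By Jensen's inequality for the probability measure $H_{4t}(x,\cdot)$,
$$\|h_{4t}(x,\cdot)\|_2^2=\sum_yH_{4t}(x,y)\,h_{4t}(x,y)\leq\big(\|h_{4t}(x,\cdot)\|_{2k}^{2k}\big)^{1/(2k-1)}\leq1+\epsilon .$$
The same holds for $h_{4t}(\cdot,y)$, and so $\tau_\infty(\epsilon)\leq8t$ by \eqref{eq:CS}.
\end{proof}

\subsection{Discrete-Time Walks}
Let $K$ be stochastic, irreducible and aperiodic, and define $\tau_\infty^{\rm d}$ using the powers $K^n$ in place of $H_t$. The appropriate pair chain is now $K\otimes K^*$, in which both coordinates move at every step. It is irreducible because $K$ is aperiodic.

\begin{theorem}\label{thm:discrete}
Let $\Psi$ be the pseudospectral profile of $K\otimes K^*$, and set
$$\Theta^{\rm d}=\sup_{\pi_*^2\leq\eta\leq1/2}\frac{\log\eta}{\log\big(1-\Psi(\eta,\eta)\big)}.$$
Then $\frac1{12}\Theta^{\rm d}\leq\tau_\infty^{\rm d}(1/4)\leq960\,\Theta^{\rm d}$.
\end{theorem}

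\begin{proof}
Let $N_S$ be the number of steps that $K\otimes K^*$ takes to leave $S$. The continuous exit time is a sum of $N_S$ independent standard exponential variables. So $\lambda(S,\eta)<1$, and $\E e^{\theta T_S}=\E(1-\theta)^{-N_S}$ for $\theta<1$. Hence Lemma~\ref{lem:exit} holds for $N_S$, with $-\log(1-\lambda(S,\eta))$ in place of $\lambda(S,\eta)$.

Define $\rho$ using $N_S$. It is a positive integer, so \eqref{eq:submult} holds, and the proof of Lemma~\ref{lem:rho} gives $\rho/3\leq\Theta^{\rm d}\leq4\rho$. In Lemmas~\ref{lem:L2}--\ref{lem:pair}, take $t=8\rho$ and replace each time integral $\int_a^b$ by the sum over $a\leq s<b$. Those proofs and the derivation of \eqref{eq:upper} are then unchanged, and give $\tau_\infty^{\rm d}(1/4)\leq320\rho$. The proof of \eqref{eq:lower} below is also unchanged, and gives $\rho\leq3\tau_\infty^{\rm d}(1/4)$.
\end{proof}

\section{Lower Bounds on Mixing Time}\label{sec:lower}

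\subsection{Matching Bounds}
The lower bounds rest on the inequality
\begin{equation}\label{eq:trivial}
\Prob_x(T_S>t)\leq H_t(x,S)\leq\pi(S)\max h_t .
\end{equation}

\begin{proof}[Proof of the lower bounds in Theorem~\ref{thm:main}]
Let $t=\tau_\infty(1/4)$. At time $t$ the heat kernel of $\hat K$ is at most $25/16$. If $S\subset\X\times\X$ has stationary measure $r\leq1/2$, then \eqref{eq:trivial} and the Markov property give $\Prob_z(T_S>3t)\leq(25r/16)^3\leq r$. Hence
\begin{equation}\label{eq:lower}
\tfrac14\,\Theta_{\hat K}\leq\rho_{\hat K}\leq3\,\tau_\infty(1/4).
\end{equation}
The same argument applies to $K$ itself.

Now let $\epsilon\leq1/4$ and $t=\tau_\infty(\epsilon)$. Take $z$ and $f$ as in the definition of $\gamma(\epsilon)$, with $\|f\|_2=1$. The function
$$e^{-zt}f-H_tf=\int_0^te^{-z(t-s)}H_s(\Delta-z)f\,ds$$
has $L^2$ norm at most $\epsilon$. Also $\|H_tf\|_2\leq\max|h_t-1|\leq\epsilon$. So $e^{-t\,{\rm Re}\,z}\leq2\epsilon\leq\sqrt\epsilon$, which gives $\tau_\infty(\epsilon)\geq\log(1/\epsilon)/(2\gamma(\epsilon))$. Since $\tau_\infty(\epsilon)\geq\tau_\infty(1/4)$, the proof is complete.
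\end{proof}

\begin{proof}[Proof of the lower bounds in Theorem~\ref{thm:range}]
At time $\tau_\infty(\epsilon)$, the heat kernels of $K$ and $\hat K_k$ are at most $1+\epsilon$ and $(1+\epsilon)^{2k}$ respectively. By \eqref{eq:trivial}, both $\rho_K(1/(1+\epsilon))$ and $\rho_{\hat K_k}((1+\epsilon)^{-2k})$ are at most $\tau_\infty(\epsilon)$. Lemma~\ref{lem:rho} gives the two lower bounds, for all $\epsilon>0$ and $k\geq1$.

For the last assertion, write $v_k=(1+\epsilon_k)^{-2k}$. Then $\epsilon_k\to\epsilon$ and $\Theta_{\hat K_k}(v_k)\leq4\tau_\infty(\epsilon_k)$. The function $t\mapsto\max|h_t-1|$ is continuous, and it is strictly decreasing because $H_s$ has positive entries for $s>0$. Therefore $\tau_\infty(\epsilon_k)\to\tau_\infty(\epsilon)$.
\end{proof}

Together, \eqref{eq:upper} and \eqref{eq:lower} remove the reversibility hypothesis from the characterization of Hermon and Peres.

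\begin{corollary}\label{cor:exit}
Every chain satisfies $\frac13\rho_{\hat K}\leq\tau_\infty(1/4)\leq320\,\rho_{\hat K}$. For reversible chains the same holds with $\rho_K$.
\end{corollary}

\subsection{The Best Monotone Bound}
For each set $S$, the worst way of raising the rates is to add a single path that runs through $S$ in the order prescribed by a test function.

\begin{lemma}\label{lem:path}
For a reversible chain, $\lambda_K^+(S,\eta)=\inf_{K'\geq K}\lambda_{K'}(S,\eta)$.
\end{lemma}

\begin{proof}
For similarly ordered $f$ and $g$, every term of \eqref{eq:dirichlet} is non-negative. So $K'\geq K$ implies $\lambda_K^+(S,\eta)\leq\lambda_{K'}^+(S,\eta)\leq\lambda_{K'}(S,\eta)$.

Conversely, let $\theta>\lambda_K^+(S,\eta)$, and choose $f\in c_0^+(S)$ for which the restricted supremum is less than $\theta$. List $S$ as $x_1,\dots,x_m$ with $f(x_1)\geq\dots\geq f(x_m)$, and pick $x_{m+1}\notin S$. Let $g_i$ be the indicator of $\{x_1,\dots,x_i\}$. It is similarly ordered with $f$, so
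$$d_i=\theta\big(\langle g_i,f\rangle+\eta\|f\|_1\big)-\EE_K(g_i,f)>0\qquad(1\leq i\leq m).$$
These inequalities persist if a small positive multiple of $\sum_ig_i$ is added to $f$. We may therefore assume that $f(x_1)>\dots>f(x_m)>f(x_{m+1})=0$.

Define $K'\geq K$ by adding $d_i/[f(x_i)-f(x_{i+1})]$ to both $\pi(x_i)K(x_i,x_{i+1})$ and $\pi(x_{i+1})K(x_{i+1},x_i)$, for $1\leq i\leq m$. The function $g_i$ varies only across the $i$th of these edges. Hence $\EE_{K'}(g_i,f)=\EE_K(g_i,f)+d_i$. In other words, the identity
$$\EE_{K'}(g,f)=\theta\big(\langle g,f\rangle+\eta\,g(x_1)\|f\|_1\big)$$
holds for $g=g_1,\dots,g_m$. By linearity it holds for every $g$ that vanishes off $S$. Since $g(x_1)\leq\|g\|_\infty$, we conclude that $\lambda_{K'}(S,\eta)\leq\theta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:monotone}]
By Lemma~\ref{lem:path} and an exchange of suprema,
\begin{equation}\label{eq:envelope}
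\Theta_K^+=\sup_{K'\geq K}\Theta_{K'}.
\end{equation}
Now apply the reversible case of Theorem~\ref{thm:main} to each $K'$.
\end{proof}

\section{Applications}\label{sec:apps}

\subsection{First Examples}

\subsubsection{The Complete Graph}
If $K(x,y)=\pi(y)$, then from any point of $S$ the time $T_S$ is exponential with rate $1-\pi(S)$. Lemma~\ref{lem:exit} gives $\lambda(S,\eta)=(1-\pi(S))/(1+\eta)$, and so $\Theta_K\asymp\log(1/\pi_*)$.

\subsubsection{The Directed Cycle}
This example shows that the pair chain is needed in Theorem~\ref{thm:main}. Let $K(x,x+1)=1$ on $\mathbb Z_n$. The walk leaves any proper subset within $n$ jumps, so $\E_xe^{T_S/2}\leq2^n$ and $\Prob_x(T_S>4n)\leq e^{-n}\leq1/n$. Thus $\Theta_K=\Theta_{K^*}\leq16n$. However, $\Delta$ has a non-zero eigenvalue with real part of order $n^{-2}$, so $\tau_\infty(1/4)$ is at least of order $n^2$. The pair chain detects this: the sum of its two coordinates is a symmetric random walk, which needs time of order $n^2$ to leave a half circle.

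\subsubsection{The Hamming Graphs}\label{sec:hamming}
On $\{1,\dots,q\}^d$, let $K$ resample a uniformly chosen coordinate. Up to a change of speed, this is simple random walk on an abelian Cayley graph. Since $h_t(x,x)=(1+(q-1)e^{-t/d})^d$,
\begin{equation}\label{eq:hamming}
\tau_\infty(1/4)\asymp d\log(qd).
\end{equation}

Take $q=d=n\geq4$. Fixing $j$ coordinates gives a set of measure $n^{-j}$, and its indicator shows that $\Lambda(v)\leq2j/n$ for $v\geq n^{-j}$. Hence
$$\int_{4\pi_*}^{16}\frac{2\,dv}{v\Lambda(v)}\geq\sum_{j=1}^{n-1}\frac{n\log n}j\geq n\log^2n .$$
So \eqref{eq:GMT} is too large by a factor of order $\log n\asymp\log\log(1/\pi_*)$. This gives a positive answer to the question in \cite{Kozma} of whether the maximal loss can occur on transitive graphs. By contrast, Theorem~\ref{thm:mlsi} below shows that the monotone bound has the right order here: $\Theta_K^+\asymp n\log n$.

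\subsection{An $L^p$ Spectral Profile}
Our results yield a family of explicit bounds in the style of \eqref{eq:GMT}, one for each $1<p\leq2$.

\begin{definition}
Let $1<p\leq2$ and $\beta=1-1/p$. For $\pi_*\leq r\leq1/2$, set
$$\Lambda_p(r)=\inf\Big\{\frac{\EE(f^{p-1},f)}{\|f\|_p^p}:\ f\geq0,\ \ 0<\|f\|_1\leq r^\beta\|f\|_p\Big\}.$$
\end{definition}

This is positive by Young's inequality, irreducibility and compactness. By H\"older's inequality, every $f\in c_0^+(S)$ with $\pi(S)\leq r$ is admissible.

\begin{theorem}\label{thm:Lp}
For every chain and $1<p\leq2$,
$$\rho_K\leq\beta\int_{\pi_*}^{1/2}\frac{dr}{r\Lambda_p(r)}+\sup_{\pi_*\leq r\leq1/2}\frac{\log(1/r)}{\Lambda_p(r)}.$$
Consequently, $\tau_\infty(1/4)$ is at most $320$ times the right side computed for $\hat K$, or for $K$ itself if $K$ is reversible.
\end{theorem}

\begin{proof}
Fix $x\in S$ with $\pi(S)\leq1/2$, and set
$$u_t(y)=\frac{\Prob_x(X_t=y,\,T_S>t)}{\pi(y)},\qquad V(t)=\|u_t\|_p^{-1/\beta}.$$
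Then $V(0)=\pi(x)$ and $\frac d{dt}\|u_t\|_p^p=-p\,\EE(u_t^{p-1},u_t)\leq0$. We have both
$$\|u_t\|_1\leq1=V(t)^\beta\|u_t\|_p\qquad\text{and}\qquad\|u_t\|_1\leq\pi(S)^\beta\|u_t\|_p .$$
It follows that
$$\beta\,(\log V)'=\frac{\EE(u_t^{p-1},u_t)}{\|u_t\|_p^p}\geq\Lambda_p\big(\min\{V,\pi(S)\}\big).$$
Thus $V$ reaches $\pi(S)$ by time $\beta\int_{\pi(x)}^{\pi(S)}dr/(r\Lambda_p(r))$. After a further time $\log(1/\pi(S))/\Lambda_p(\pi(S))$, we have
$$\Prob_x(T_S>t)=\|u_t\|_1\leq\big(\pi(S)/V(t)\big)^\beta\leq\pi(S).$$
The last assertion follows from Corollary~\ref{cor:exit}.
\end{proof}

For $p=2$, Lemma 2.1 of \cite{GMT} gives $\Lambda_2(r)\geq\Lambda(8r)/4$, and the right side is at most a constant times the integral in \eqref{eq:GMT} with $\epsilon=1/4$. The gain comes from the factor $\beta$, whenever $p$ can be taken close to $1$ without much loss in $\Lambda_p$.

\subsection{Modified Log-Sobolev Inequalities}
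In this section $K$ is stochastic, and $\kappa$ is the smallest positive off-diagonal entry of $K$ or $K^*$. Write $\ent(F)=\pi(F\log F)-\pi(F)\log\pi(F)$.

\begin{definition}
The modified log-Sobolev constant $\alpha$ is the largest number such that
$$\alpha\,\ent(F)\leq\min\big\{\EE_K(\log F,F),\ \EE_{K^*}(\log F,F)\big\}\qquad\text{for all }F>0 .$$
\end{definition}

For reversible chains this is the usual constant. It is known to bound the total variation mixing time by a multiple of $\alpha^{-1}\log\log(1/\pi_*)$; see \cite{BT}. Salez, Tikhomirov and Youssef \cite{STY} showed that it exceeds the log-Sobolev constant by at most a factor of order $\log(1/\kappa)$. With \cite{DS} or \eqref{eq:GMT}, this bounds $\tau_\infty$ by a multiple of $\alpha^{-1}\log(1/\kappa)\log\log(1/\pi_*)$. We replace the product of logarithms by their sum.

\begin{theorem}\label{thm:mlsi}
There is a universal constant $C$ such that
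$$\tau_\infty(1/4)\leq\frac C\alpha\Big(\log\log\frac1{\pi_*}+\log\frac1\kappa+4\Big).$$
If $K$ is reversible, the same bound holds for $\Theta_K^+$.
\end{theorem}

The Hamming walk has $\alpha\geq1/d$ by tensorization, and $\kappa=1/(qd)$. So by \eqref{eq:hamming} the bound has the right order for all $q$ and $d$.

The proof goes through a $p$-log-Sobolev inequality in the sense of \cite{MOS}. We borrow from Salez and Youssef \cite{SY} the idea that an extremizer is automatically log-Lipschitz.

\begin{lemma}\label{lem:plsi}
Let $\beta=1/(2+\log(1/\kappa))$. For every $F\geq0$,
$$\EE(F^\beta,F^{1-\beta})\geq\frac{\alpha\beta}{30}\,\ent(F).$$
\end{lemma}

\begin{proof}
Put $Q(x,y)=\pi(x)K(x,y)$ and
$$\mathcal D(F)=\frac{\EE(F^\beta,F^{1-\beta})}\beta=\frac1\beta\Big(\pi(F)-\sum_{x,y}Q(x,y)F(x)^{1-\beta}F(y)^\beta\Big).$$

\emph{Step 1: regular functions.} For $F>0$, let $s_{xy}=\log(F(y)/F(x))$. Since $\sum_{x,y}Q(x,y)[F(y)-F(x)]=0$,
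\begin{align*}
\mathcal D(F)&=\sum_{x,y}Q(x,y)F(x)\,\phi_\beta(s_{xy}),&\phi_\beta(s)&=e^s-1-(e^{\beta s}-1)/\beta,\\
\EE(\log F,F)&=\sum_{x,y}Q(x,y)F(x)\,\phi_0(s_{xy}),&\phi_0(s)&=e^s-1-s .
\end{align*}
For $s\geq0$, convexity gives $\phi_\beta'(s)=e^s-e^{\beta s}\geq(1-\beta)(e^s-1)$. For $-2/\beta\leq s\leq0$, it gives
$$-\phi_\beta'(s)=e^{\beta s}\big(1-e^{(1-\beta)s}\big)\geq e^{-2}(1-\beta)(1-e^s).$$
Since $\beta\leq1/2$ and $2e^2<15$, integration from $0$ shows that $\phi_\beta\geq\phi_0/15$ on $[-2/\beta,\infty)$. Hence
\begin{equation}\label{eq:regular}
\mathcal D(F)\geq\tfrac\alpha{15}\,\ent(F)\qquad\text{if }s_{xy}\geq-2/\beta\text{ whenever }K(x,y)>0 .
\end{equation}

\emph{Step 2: minimizers are regular.} Fix a function $W\geq-\log2$ with $\pi(e^W)=1$. For $0\leq b\leq\alpha/15$, let
$$m(b)=\min\{\mathcal D(F)-b\,\pi(FW):\ F\geq0,\ \pi(F)=1\}.$$
Here $b\leq1$, because expanding the definition of $\alpha$ around $F=1$ gives $\alpha\leq2\lambda_1\leq4$.

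Suppose that $m(b)\geq-1$, and let $F$ be a minimizer. By homogeneity, $F$ minimizes $\mathcal D(F)-b\,\pi(FW)-m(b)\pi(F)$ over all non-negative functions. If $F(y)=0<F(x)$ and $K(x,y)>0$, then the derivative of this functional in $F(y)$ is $-\infty$. So $F>0$ by irreducibility. Setting the derivative in $F(y)$ equal to zero and discarding a non-negative sum, we find
$$\sum_xK^*(y,x)\Big(\frac{F(x)}{F(y)}\Big)^{1-\beta}\leq\frac1\beta-b\,W(y)-m(b)\leq\frac1\beta+2\leq\frac2\beta .$$
Write $L=\log(1/\kappa)$, so that $\log(2/\beta)\leq1/\beta=L+2$. Whenever $K(x,y)>0$, we get
$$-\beta s_{xy}\leq\frac\beta{1-\beta}\Big(L+\log\frac2\beta\Big)\leq\frac{2L+2}{L+1}=2 .$$
Now \eqref{eq:regular} and the entropy inequality $\ent(F)\geq\pi(FW)$ show that $m(b)\geq0$.

\emph{Step 3: conclusion.} The function $m$ is continuous, $m(0)=0$, and by Step 2 it takes no value in $[-1,0)$. Therefore $m(\alpha/15)\geq0$ for every admissible $W$. Given $F\geq0$ with $\pi(F)=1$, take $W=\log\frac{1+F}2$. Then $W\geq\frac12\log F$, and so $\mathcal D(F)\geq\frac\alpha{15}\pi(FW)\geq\frac\alpha{30}\ent(F)$.
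\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mlsi}]
Take $\beta$ as in Lemma~\ref{lem:plsi}, and $p=1/(1-\beta)$. Let $f\geq0$ satisfy $\|f\|_p=1$ and $\|f\|_1\leq r^\beta$, and put $F=f^p$. Jensen's inequality for the probability measure $F\pi$ gives $\|f\|_1=\pi(F^{1-\beta})\geq e^{-\beta\,\ent(F)}$. So $\ent(F)\geq\log(1/r)$, and Lemma~\ref{lem:plsi} yields
$$\Lambda_p(r)\geq\frac{\alpha\beta}{30}\log\frac1r .$$
By Theorem~\ref{thm:Lp},
\begin{equation}\label{eq:rho-mlsi}
\rho_K\leq\frac{30}\alpha\Big(\log\log_2\frac1{\pi_*}+\log\frac1\kappa+2\Big).
\end{equation}

Apply \eqref{eq:rho-mlsi} to the stochastic matrix $\frac12(K\otimes I+I\otimes K^*)$, which is the pair chain at half speed. Its least stationary probability is $\pi_*^2$, and $\kappa$ is replaced by $\kappa/2$. Its modified log-Sobolev constant is at least $\alpha/2$, by the subadditivity of entropy for product measures. Corollary~\ref{cor:exit} now gives the first assertion.

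If $K$ is reversible and $K'\geq K$, then $\Lambda_p$ is at least as large for $K'$ as for $K$, because $f^{p-1}$ and $f$ are similarly ordered. So the right side of \eqref{eq:rho-mlsi} also bounds $\rho_{K'}$. The second assertion follows from Lemma~\ref{lem:rho} and \eqref{eq:envelope}.
\end{proof}

\subsection{The Bases-Exchange Walk}
Consider a matroid of rank $r$ on $n$ elements, with at least two bases. The bases-exchange walk deletes a uniformly chosen element of the current basis, and then moves to a uniformly chosen basis containing the remaining elements. It is reversible with respect to the uniform distribution. Cryan, Guo and Mousa \cite{CGM} proved that it satisfies $\alpha\geq1/r$.

\begin{corollary}
The bases-exchange walk satisfies $\tau_\infty(1/4)=O(r\log n)$, in both continuous and discrete time.
\end{corollary}

\begin{proof}
We have $\kappa\geq1/(rn)$ and $\pi_*\geq n^{-r}$, so Theorem~\ref{thm:mlsi} gives the continuous-time bound. The kernel is a composition of the deletion step with its adjoint, so its eigenvalues $\mu$ lie in $[0,1]$. Since $\mu^m\leq e^{-m(1-\mu)}$, we get $K^m(x,x)\leq H_m(x,x)$. For even $m$, the discrete $L^\infty$ distance is attained on the diagonal, and the discrete-time bound follows.
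\end{proof}

The route through \cite{STY} gives $O(r\log n\cdot\log(r\log n))$. In continuous time the order $r\log n$ cannot be improved: the Hamming walk of Section~\ref{sec:hamming} is the bases-exchange walk of a partition matroid with $r=d$ and $n=qd$.

\end{document}
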